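\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\vol}{vol}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bo}{\mathcal{B}^{\circ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dn}{^{\downarrow}}

\title{Flips and the Baues Problem for Positroid Subdivisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
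We study all subdivisions, regular or not, of a positroid polytope into positroid polytopes. We prove that the poset of proper subdivisions is homotopy equivalent to a sphere, of dimension one less than the complexity of the torus action on the positroid variety. This answers the generalized Baues problem for positroid subdivisions.

We then show that any two subdivisions of a hypersimplex into series-parallel positroid polytopes are connected by flips. The same holds for the polytopes of lattice path matroids and lattice path delta matroids, where every such subdivision can be flipped to the decomposition into snakes. Both results rest on an acyclicity theorem for the cells of an arbitrary positroid subdivision.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The polytope of a lattice path matroid \cite{BMN} can be cut into the polytopes of the snakes in its skew-diagram. This was shown by Bidkhori \cite{Bid}, and Chen, Sanchez, Veliz, and Ying \cite{CSVY} found the analogous decomposition for lattice path delta matroids. Both are examples of \textbf{positroid subdivisions}, that is, face-to-face subdivisions whose cells are integer translates of positroid polytopes. Such subdivisions also appear in tropical geometry and in the study of the $m=2$ amplituhedron \cite{LPW,PSW}.

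The \emph{regular} positroid subdivisions are well understood. Those of the hypersimplex $\Delta_{k,n}$ correspond to the cones of the positive tropical Grassmannian, a complete fan of dimension $(k-1)(n-k-1)$ \cite{SW05,SW21,LPW,ALS}. Hence the proper ones form a sphere, and the finest ones are connected by crossing walls. See \cite{BEW,KSS} for related work on flag varieties. However, Speyer and Williams \cite{SW21} found a positroid subdivision that is not regular, and such subdivisions are invisible to the tropical theory.

Whether non-regular subdivisions change the homotopy type of a poset of subdivisions is the \textbf{generalized Baues problem} of Billera, Kapranov, and Sturmfels \cite{BKS}; see \cite{Rei}. In general they do \cite{RZ}. Even the weaker expectation that all finest subdivisions are connected by flips fails for triangulations of point sets \cite{San} and of products of two simplices \cite{Liu}. One of the few positive answers in all dimensions is for cyclic polytopes, due to Rambau \cite{Ram} and Rambau--Santos \cite{RS}.

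The goal of this paper is to give a positive answer for positroid subdivisions. For a positroid polytope $P$, let $\Pi(P)$ be its positroid cell, and define the \textbf{complexity}
\[\cx(P)=\dim\Pi(P)-\dim P.\]
Let $\Bo(P)$ be the poset of all positroid subdivisions of $P$ other than the trivial one, ordered by refinement. We prove the following in Section \ref{sec:baues}.

\begin{maintheorem}\label{thm:A}
For every positroid polytope $P$, the poset $\Bo(P)$ is homotopy equivalent to a sphere of dimension $\cx(P)-1$. In particular, for $0<k<n$,
\[\Bo(\Delta_{k,n})\simeq S^{(k-1)(n-k-1)-1}.\]
\end{maintheorem}

Here $S^{-1}$ is empty. For $k=2$ the poset is the face poset of the boundary of the associahedron. To our knowledge, for general $k$ it was not known to be connected.

In Section \ref{sec:flips} we turn to flips. A positroid subdivision is \textbf{fine} if all its cells have complexity zero; equivalently, its maximal cells are series-parallel. Two fine subdivisions differ by a \textbf{flip} if they are the only two proper refinements of some positroid subdivision. A \textbf{lattice path polytope} is an $(n-1)$-dimensional polytope
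\[\Big\{x\in\RR^n \;\Big|\; \sum_i x_i=k,\quad l_j\le x_j\le u_j,\quad a_j\le x_1+\dots+x_j\le b_j\Big\}\]
with integer bounds.

\begin{maintheorem}\label{thm:B}
Any two fine positroid subdivisions of a lattice path polytope are connected by a sequence of flips. This applies to all hypersimplices, to connected lattice path matroids, and to linked lattice path delta matroids.
\end{maintheorem}

We follow the strategy of \cite{Ram,RS}, in which a subdivision is simplified by removing its cells one after another in a suitable stacking order. The new difficulty is that many walls are parallel to the stacking direction, and cells sharing such a wall have to be removed together. Call a wall between two maximal cells \textbf{vertical} if it is parallel to $e_1-e_n$, and \textbf{horizontal} otherwise. Our main technical result is proved in Section \ref{sec:stacking}.

\begin{maintheorem}\label{thm:C}
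Let $\Sigma$ be a positroid subdivision of an $(n-1)$-dimensional alcoved polytope, where $n\ge4$. There is a real function on the maximal cells of $\Sigma$ that is constant across every vertical wall and increases strictly across every horizontal wall in the direction $e_1-e_n$.
\end{maintheorem}

If $\Sigma$ is regular, one can take the slope of the height function, as in Edelsbrunner's acyclicity theorem \cite{Ede}. In general there is no height function, and we instead straighten walks in a distributive lattice, in the spirit of Maurer's homotopy theorem \cite{Mau}. Section \ref{sec:columns} turns Theorem \ref{thm:C} into two operations on subdivisions, which drive the remaining proofs.

We make no claim about tilings that are not face-to-face, and we do not know whether Theorem \ref{thm:B} extends to all positroid polytopes.

\section{Positroid Subdivisions}

\subsection{Alcoves and Positroids}

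Put $r=n-1$. On the hyperplane $\sum x_i=k$ we use the coordinates $Y_j=x_1+\dots+x_j$ for $j\in[r]$, with standard basis $\eps_1,\dots,\eps_r$. Write $\eps_G=\sum_{j\in G}\eps_j$ and $\one=\eps_{[r]}$. The vector $\one$ corresponds to $e_1-e_n$, and we call this direction \textbf{up}. We order $\ZZ^r$ coordinatewise.

The \textbf{interval sums} are the functions $Y_j$ and $Y_j-Y_l$. A polytope is \textbf{alcoved} if it is cut out by integer bounds on interval sums \cite{LP}. This notion is invariant under rotating the coordinates $x_i$. Horizontal walls have the form $Y_j=\text{const}$, and vertical walls have the form $Y_j-Y_l=\text{const}$. The chains $p_0<\dots<p_s\le p_0+\one$ in $\ZZ^r$ are the simplices of a triangulation of $\RR^r$, and every alcoved polytope is a subcomplex of it. The maximal simplices are called \textbf{alcoves}.

From now on, integer translates of positroid polytopes are also called positroid polytopes. Faces of cells are called cells, and $\Sigma\le\Sigma'$ means that $\Sigma$ refines $\Sigma'$. An \textbf{octahedron} of a positroid polytope is a face given by a $U_{2,4}$ minor. It has exactly two proper positroid subdivisions. We use the following known facts.

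\begin{enumerate}
\item[(P1)] Positroid polytopes are exactly the alcoved matroid polytopes. They are closed under faces and under $Y\mapsto-Y$. The components of a positroid are positroids on the blocks of a noncrossing partition, every such direct sum is a positroid, and $\Pi$ is the product of the cells of the components \cite{ARW}.
\item[(P2)] If $Q\subsetneq P$ are positroid polytopes, then $\Pi(Q)$ lies in the boundary of $\Pi(P)$, so $\dim\Pi(Q)<\dim\Pi(P)$ \cite{Pos,Oh}.
\item[(P3)] We have $\cx(P)\ge0$. Equality holds if and only if $P$ has no octahedron, if and only if all components are series-parallel, loops, or coloops \cite{LPW,SW21}.
\item[(P4)] The valuations of the Pl\"ucker coordinates of a point of $\Pi(P)$ over the real Puiseux series induce a positroid subdivision of $P$ \cite[Theorem A]{BEW}.
\end{enumerate}

By (P2), complexity does not increase when we pass to a face. It drops when we pass to a smaller positroid polytope of the same dimension.

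We also use the \textbf{splicing property} of matroid polytopes. Suppose that a sum $\sum_{i\in I}x_i$ is extremal on a matroid polytope at two points. Then the point that agrees with one of them on $I$ and with the other outside $I$ also lies in the polytope. This holds because the face in question is the polytope of a direct sum along $I$.

\subsection{Bridges}

For a set $X$ in the strip $0\le x_1,x_n\le1$, the \textbf{column} under $X$ is
\[X\dn=(X-\RR_{\ge0}\one)\cap\{x_1\ge0,\ x_n\le1\}.\]

\begin{proposition}\label{prop:bridge}
Let $C$ and $P$ be positroid polytopes in the strip.
\begin{enumerate}
\item[(a)] $C\dn$ is a positroid polytope. If $C\dn\ne C$, then $\dim\Pi(C\dn)=\dim\Pi(C)+1$.
\item[(b)] There is at most one positroid polytope $Q\ne P$ with $Q\dn=P$.
\item[(c)] If $P$ is connected and $n\ge2$, then such a $Q$ exists after rotating the coordinates.
\end{enumerate}
\end{proposition}

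\begin{proof}
The set $C\dn$ is the intersection of the integral generalized permutohedron $C+[0,1](e_n-e_1)$ with a box. So it is a matroid polytope. Its bases are the bases $B$ of $C$, together with the sets $B\setminus1\cup n$ for $1\in B$ and $n\notin B$. This is the positroid obtained by attaching a bridge between the adjacent elements $1$ and $n$.

We refer to \cite{Pos} and \cite[Section 7]{Lam} for the effect of a bridge on the bounded affine permutation $f$, whose length is the codimension of the cell. If the bridge changes the positroid, then it multiplies $f$ by the corresponding simple transposition and lowers the length by one. This gives (a) and (b). For a connected positroid, every ascent of $f$ comes from a bridge in this way. Every affine permutation has an ascent, which gives (c).
\end{proof}

\section{Stacking the Cells}\label{sec:stacking}

In this section, $P$ is an alcoved polytope of dimension $r\ge3$ and $\Sigma$ is a positroid subdivision of $P$. Every chain $p_0<\dots<p_s\le p_0+\one$ in $P$ lies in a cell. Since cells meet in faces, we have the following principle.
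\begin{equation}\tag{M}
\parbox{0.8\textwidth}{If two points lie in a common cell, then every cell containing their midpoint contains both of them.}
\end{equation}

\subsection{The Lattice of Vertical Edges}

Let
\[\Lambda=\{p\in\ZZ^r \mid p\in P,\ p+\one\in P\}.\]
This set is defined by bounds on interval sums, so it is closed under the coordinatewise operations $\wedge$ and $\vee$.

If $p<p'$ in $\Lambda$, then $p+\eps_j\in\Lambda$ for some $j$ with $p_j<p'_j$. Otherwise, each such $j$ is blocked by an upper bound on some $Y_j-Y_l$ that is tight at $p$, and then $p_l<p'_l$ as well. We would obtain a cycle of tight bounds, forcing an interval sum to be constant on $P$. Hence any $p\le p'$ are joined by an increasing path of unit steps in $\Lambda$.

The least vertex of an alcove of $P$ lies in $\Lambda$, and we call it the \textbf{base} of the alcove. Every $p\in\Lambda$ is a base. The alcoves with base $p$ fill the convex set $P\cap(p+[0,1]^r)$, so they are connected through vertical facets. Two alcoves sharing a horizontal facet have bases $p$ and $p+\eps_j$. Conversely, any two such elements of $\Lambda$ are the bases of adjacent alcoves of $P$. To see this, perturb the midpoint of $p+\eps_j$ and $p+\one$ inside the hyperplane $Y_j=p_j+1$, which meets the interior of $P$.

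\begin{definition}
Let $p,p'\in\Lambda$ with $p<p'<p+\one$. The pair $(p,p')$ is \textbf{flat} if $p$ and $p'+\one$ lie in a common cell.
\end{definition}

In this case, by (M), every cell containing $p'$ and $p+\one$ contains all of $p$, $p'$, $p+\one$, and $p'+\one$. In particular, two adjacent alcoves with bases $p$ and $p+\eps_j$ lie in the same cell if and only if $(p,p+\eps_j)$ is flat.

For distinct $\alpha,\beta\in[r]$, let $G(\alpha,\beta)$ be the set of indices strictly between them.

\begin{lemma}\label{lem:local}
If $p<p'<p''<p+\one$ lie in $\Lambda$, then
\begin{enumerate}
\item[(a)] $(p,p'')$ is flat if and only if $(p,p')$ and $(p',p'')$ are flat.
\end{enumerate}
Now suppose that $p$, $p+\eps_\alpha$, and $q=p+\eps_\alpha+\eps_\beta$ lie in $\Lambda$, and that $G=G(\alpha,\beta)$ is nonempty.
\begin{enumerate}
\item[(b)] If $p+\eps_\beta\in\Lambda$, the pair $(p+\eps_\beta,q)$ is flat, and $(p,p+\eps_\alpha)$ is not, then $q+\eps_G\in\Lambda$ and $(q,q+\eps_G)$ is flat.
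\item[(c)] If $p+\eps_\beta\in\Lambda$, the pair $(p,p+\eps_\alpha)$ is flat, and $(p+\eps_\beta,q)$ is not, then $p-\eps_G\in\Lambda$ and $(p-\eps_G,p)$ is flat.
\item[(d)] If $p+\eps_\beta\notin\Lambda$, then $p-\eps_G\in\Lambda$ and $(p-\eps_G,p)$ is flat.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $C$ be a cell containing $p$, $p'$, $p''$, and $p+\one$. If the two smaller pairs are flat, then (M) gives first $p'+\one\in C$ and then $p''+\one\in C$. Conversely, suppose that $(p,p'')$ is flat. Then $p''+\one\in C$, so $(p',p'')$ is flat. Moreover, $C$ contains the midpoint of $p''$ and $p'+\one$. So $p'+\one\in C$, and $(p,p')$ is flat.

(b) Let $C$ be a cell containing the chain $p+\eps_\beta<q<p+\one<p+\eps_\beta+\one$. By flatness, $q+\one\in C$. We claim that $Y_\alpha-Y_\beta$ attains its maximum on $C$ at the points $q$, $q+\one$, and $p+\one$, where it has the same value.

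Suppose not, and let $z=p+\eps_\alpha+\one$. Every other interval sum takes at $z$ the value that it takes at $p+\one$ or at $q+\one$. As $C$ is alcoved, we get $z\in C$. Let $D$ be a cell containing the chain $p<p+\eps_\alpha<q<p+\one$. The midpoint of $q$ and $p+\one$ is also the midpoint of $z$ and $p+\eps_\beta$, so $z\in D$ by (M). Then $(p,p+\eps_\alpha)$ is flat, a contradiction.

We may therefore splice. Take the coordinates $x_i$ occurring in $Y_\alpha-Y_\beta$ from $p+\one$, and take the others from $q$ or from $q+\one$. This gives the points $q+\eps_G$ and $q+\eps_G+\one$ of $C$, which proves (b).

(c) This follows from (b) by applying $Y\mapsto-Y$.

(d) Every interval sum other than $Y_\beta-Y_\alpha$ takes at $p+\eps_\beta$ the value that it takes at $p$ or at $q$, and likewise after adding $\one$. Hence $Y_\beta-Y_\alpha$ attains its maximum on $P$ at $p$, $q$, and $p+\one$. Let $C$ be a cell containing these three points. Splicing $q$ into $p$ and into $p+\one$ gives the points $p-\eps_G$ and $p-\eps_G+\one$ of $C$.
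\end{proof}

We will use flat pairs in the following form.

\begin{corollary}\label{cor:step}
Suppose that $(x,x+\eps_G)$ is flat, and that $z\in\Lambda$ satisfies $z_\gamma>x_\gamma$ for some $\gamma\in G$. Then there is a flat pair $(x,x+\eps_\delta)$ with $z_\delta>x_\delta$.
\end{corollary}

\begin{proof}
Take the first step of an increasing path from $x$ to $(x+\eps_G)\wedge(x\vee z)$, and apply Lemma \ref{lem:local}(a).
\end{proof}

\subsection{Straightening Walks}

A \textbf{walk} is a sequence of unit steps in $\Lambda$ in which every down step is flat. Up steps are unrestricted. We write $+j$ and $-j$ for steps by $\eps_j$ and $-\eps_j$. A walk is \textbf{direct} if it has no two opposite steps in the same coordinate, so that its length is the $\ell_1$-distance between its endpoints.

Two walks are \textbf{equivalent} if they are related by a sequence of the following moves:
\begin{itemize}
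\item insert or delete a flat step followed by its reverse;
\item exchange two consecutive steps in different coordinates, provided that the result is a walk.
\end{itemize}
By Lemma \ref{lem:local}(a), if one increasing path around a unit square of $\Lambda$ is entirely flat, then so is the other. It follows that both moves preserve the property of containing a step that is not flat. It also follows that two consecutive steps of the same sign can be exchanged whenever the fourth vertex of their square lies in $\Lambda$. For steps of opposite signs, the fourth vertex is a meet or a join, so it always lies in $\Lambda$.

\begin{proposition}\label{prop:straight}
Every walk is equivalent to a direct walk.
\end{proposition}

\begin{proof}
We induct on the length. Suppose, for a contradiction, that $\omega$ is not direct and is not equivalent to a shorter walk. By induction, every proper subwalk of $\omega$ is direct. Hence the first and last steps are opposite steps in one coordinate $b$. Applying $Y\mapsto-Y$ and reversing the walk if necessary, we may write
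\[\omega=(+b)\,\mu\,(-b),\]
where $\mu$ is a nonempty direct walk from $p$ to $q$ with no step in the coordinate $b$. Whatever we prove about $\mu$ holds for all direct walks equivalent to $\mu$.

Every vertex $x$ of $\mu$ satisfies $x\le p\vee q$. Therefore
\[x-\eps_b=x\wedge\big((p-\eps_b)\vee(q-\eps_b)\big)\in\Lambda.\]
Call $x$ a \emph{tie} if $(x-\eps_b,x)$ is flat.

\smallskip\noindent\textbf{Step 1:} \emph{No interior vertex of $\mu$ is a tie.}

Otherwise, insert $(-b)(+b)$ at this vertex. This splits $\omega$ into two walks, each shorter than $\omega$ and not direct. By induction each can be shortened by at least two, so $\omega$ can be shortened.

\smallskip\noindent\textbf{Step 2:} \emph{The first step of $\mu$ is a down step $-c$, and its last step is an up step $+c'$.}

The first step of $\mu$ cannot be exchanged with $+b$, since the result would have a proper subwalk that is not direct. An up step could be exchanged, so the first step is down. In the same way, the last step of $\mu$ cannot be exchanged with $-b$, so it is up.

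\smallskip\noindent\textbf{Step 3:} \emph{No coordinate in $G(b,c)$ increases along $\mu$, and no coordinate in $G(b,c')$ decreases. Consequently, $c$ and $c'$ lie on opposite sides of $b$.}

Suppose that some coordinate in $G=G(b,c)$ increases. Since $(+b)(-c)$ cannot be exchanged, Lemma \ref{lem:local}(b) shows that $(p,p+\eps_G)$ is flat. By Corollary \ref{cor:step}, there is a flat step $+\delta$ from $p$ with $q_\delta>p_\delta$. The walk $(-\delta)\mu$ is shorter than $\omega$, so it is equivalent to a direct walk $\mu'$. Then $(+\delta)\mu'$ is a direct walk equivalent to $\mu$ that begins with an up step. This contradicts Step 2.

Similarly, suppose that some coordinate in $G'=G(b,c')$ decreases. Then $(q,q+\eps_{G'})$ is flat, so there is a flat step $+\delta$ from $q$ with $p_\delta>q_\delta$. Straightening $\mu(+\delta)$ and appending $-\delta$ gives a direct walk equivalent to $\mu$ that ends with a down step. This again contradicts Step 2.

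Finally, $c\ne c'$ because $\mu$ is direct. If they were on the same side of $b$, one of them would lie strictly between $b$ and the other, which we have just excluded.

\smallskip\noindent\textbf{Step 4:} \emph{The contradiction.}

Let the $i$th step of $\mu$ be the first one on the opposite side of $b$ from $c$. Choose $\mu$ among equivalent direct walks so that $i$ is as small as possible. We assume $c<b$, the other case being symmetric. Steps $i-1$ and $i$ are then in coordinates $a$ and $d$ with $a<b<d$. They cannot be exchanged. For $i\ge3$ this follows from minimality, and for $i=2$ the resulting walk would violate Step 2 or Step 3. Put $G=G(a,d)$, so that $b\in G$. There are three cases.

\emph{Case 1: the two steps have the same sign.} The fourth vertex of their square is not in $\Lambda$. By Lemma \ref{lem:local}(d), the lowest of their three vertices, say $x$, has $(x-\eps_G,x)$ flat. So $x$ is a tie by Lemma \ref{lem:local}(a). It is an interior vertex by Step 2, and this contradicts Step 1.

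\emph{Case 2: the steps are $(-a)(+d)$.} By Lemma \ref{lem:local}(c) and (a), the vertex between them is a tie. This contradicts Step 1.

\emph{Case 3: the steps are $(+a)(-d)$.} Let $x$ be the vertex between them, and write $\mu=\mu_1(-d)\mu_2$. By Lemma \ref{lem:local}(b), the pair $(x,x+\eps_G)$ is flat. The coordinate $a$ increases along $\mu$, so Step 3 gives $a<c$. Thus $c\in G$ and $p_c>x_c$. By Corollary \ref{cor:step}, there is a flat step $+\delta$ from $x$ with $p_\delta>x_\delta$, and necessarily $\delta<b$. Straighten $\mu_1(+\delta)$ to a direct walk $\mu_1'$ of length $i-2$. Then $\mu_1'(-\delta)(-d)\mu_2$ is a direct walk equivalent to $\mu$ with the same value of $i$, and it falls under Case 1.
\end{proof}

\subsection{Layers}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Proposition \ref{prop:straight}, a closed walk is equivalent to the empty walk, so all its steps are flat. Hence, after contracting the flat steps of $\Lambda$, the remaining up steps form an acyclic directed graph. So there is a function $m\colon\Lambda\to\RR$ that is constant along flat steps and increases strictly along all other up steps.

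Assign to each alcove the value of $m$ at its base. This value does not change across a vertical facet. Across a horizontal facet, it is constant if the two alcoves lie in the same cell, and it increases otherwise. It therefore defines the required function on maximal cells.
\end{proof}

A \textbf{layer} of $\Sigma$ is a class of maximal cells under the equivalence relation generated by sharing a vertical wall. A layer is \textbf{directly below} another if one of its cells lies below a cell of the other across a horizontal wall.

\begin{corollary}\label{cor:layers}
The relation of being directly below has no cycles. Exactly one layer has no layer directly below it, namely the one containing the alcoves with base $\min\Lambda$.
\end{corollary}

\begin{proof}
The first claim is Theorem \ref{thm:C}. Layers correspond to the classes of $\Lambda$ connected by flat steps. If a class does not contain $\min\Lambda$, then there is an up step into one of its minimal elements. This step is not flat, so there is a layer directly below. By acyclicity, the remaining layer has none.
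\end{proof}

We call this the \textbf{bottom layer}, and write $I(\Sigma)$ for the union of its cells, which we call \textbf{low}. A \textbf{next layer} is any other layer that has only the bottom layer directly below it. If $I(\Sigma)\ne P$, then next layers exist.

Suppose that $\Sigma\le\Sigma'$. Each layer of $\Sigma$ lies in one layer of $\Sigma'$. Corollary \ref{cor:layers} shows that $I(\Sigma')$ is a union of layers of $\Sigma$ that contains $I(\Sigma)$ and is closed under passing directly below. Hence, if $I(\Sigma')\ne I(\Sigma)$, then $I(\Sigma')$ contains a next layer of $\Sigma$.

\section{Columns}\label{sec:columns}

In this section, $P$ is an alcoved polytope of dimension $r\ge3$ in the strip $0\le x_1,x_n\le1$, and $P=P\dn$. We call such a polytope \textbf{closed}. A horizontal facet of a polytope is \textbf{upper} or \textbf{lower} according to whether the polytope lies below or above it. The \textbf{roof} is the union of the upper facets, and the \textbf{floor} is the union of the lower facets.

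The lower facets of a low cell $C$ lie in the floor of $P$, so $C=C\dn$. Thus $C$ is the union of the columns under its upper facets.

We define two operations. All the new cells are positroid polytopes by Proposition \ref{prop:bridge}. To check that we obtain subdivisions, we use a standard criterion: full-dimensional polytopes that cover $P$ and have disjoint interiors form a subdivision if any two that meet in codimension one do so in a common facet \cite[Section 4.5]{DRS}. In both operations, only vertical facets of columns need to be checked.

\begin{lemma}\label{lem:flat}
Replace each low cell of $\Sigma$ by the columns under its upper facets. The result $\Sigma^\flat$ is a positroid subdivision with $\Sigma^\flat\le\Sigma$ and $I(\Sigma^\flat)=I(\Sigma)$. If $\Sigma\le\Sigma'$ and $I(\Sigma)=I(\Sigma')$, then $\Sigma^\flat\le\Sigma'^\flat$.
\end{lemma}

\begin{proof}
A vertical facet of a new column is the column under a codimension-two cell of $\Sigma$. Suppose that two such facets overlap. Either they come from the same low cell, or they lie in a vertical wall between two low cells. In both cases the two codimension-two cells lie at the same height over the overlap. So their relative interiors meet, and they coincide.

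The new columns have no lower facets inside $P$, and the other layers are unchanged. Hence $I(\Sigma^\flat)=I(\Sigma)$ by Corollary \ref{cor:layers}. For the last claim, each upper facet of a low cell of $\Sigma$ lies in an upper facet of a low cell of $\Sigma'$.
\end{proof}

Now suppose that $\Sigma=\Sigma^\flat$, and let $C$ be a cell of a next layer. Each lower facet $F$ of $C$ either lies in the floor of $P$ or has the low cell $F\dn$ beneath it. Therefore $C\dn$ is the union of $C$ and some low cells.

\begin{lemma}\label{lem:merge}
Suppose that $\Sigma=\Sigma^\flat$, and let $\cA$ be a nonempty set of next layers. Merge each cell $C$ of these layers with the low cells under it, forming $C\dn$. The result $\Sigma^{\cA}$ is a positroid subdivision with $\Sigma\le\Sigma^{\cA}$, and $I(\Sigma^{\cA})$ is the union of $I(\Sigma)$ and the layers in $\cA$. If $\Sigma\le\Sigma'$ and $I(\Sigma')$ contains the layers in $\cA$, then $\Sigma^{\cA}\le\Sigma'$.
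\end{lemma}

\begin{proof}
Consider a vertical facet of some $C\dn$ that is not in the boundary of $P$. It has the form $\Psi\dn$, where $\Psi$ is a face of $C$ of codimension one or two.

In the first case, $\Psi$ is a vertical wall of $\Sigma$. The cell $C'$ across it is in the same layer, so $\Psi\dn$ is a common facet of $C\dn$ and $(C')\dn$. In the second case, $\Psi$ lies in a lower facet $F$ of $C$, and $\Psi\dn$ is a facet of the low cell $F\dn$ of $\Sigma$. The vertical facets of the unmerged low cells are also facets of cells of $\Sigma$, and two such facets coincide if they overlap. So $\Sigma^{\cA}$ is a subdivision.

The description of $I(\Sigma^{\cA})$ follows from Corollary \ref{cor:layers}, as in Lemma \ref{lem:flat}. Finally, a cell $C$ of a layer in $\cA$ lies in a low cell $D=D\dn$ of $\Sigma'$, so $C\dn\subseteq D$.
\end{proof}

Neither operation changes the subdivision induced on the roof of $P$.

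\begin{example}
Positroid subdivisions of $\Delta_{2,n}$ are dissections of an $n$-gon. The horizontal walls are the diagonals at one vertex, and the layers are the regions between consecutive such diagonals. For a triangulation, merging the next layer deletes the first of these diagonals. Applying $\flat$ then inserts the other diagonal of the resulting quadrilateral.
\end{example}

\section{The Poset of Subdivisions}\label{sec:baues}

We use two standard tools \cite[Section 10]{Bjo}. An idempotent order-preserving map $f$ of a poset with $f\le\mathrm{id}$ is a deformation retraction onto its image. By Quillen's fiber lemma, an inclusion of posets $X\subseteq Z$ is a homotopy equivalence if $\{x\in X\mid x\ge z\}$ is contractible for every $z\in Z\setminus X$.

\begin{lemma}\label{lem:product}
If $P=P_1\times\dots\times P_s$ is the decomposition of a positroid polytope into components, then $\Bo(P)$ is homeomorphic to the join of the posets $\Bo(P_i)$.
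\end{lemma}

\begin{proof}
Every maximal cell of a positroid subdivision is a product $C_1\times\dots\times C_s$, and two cells sharing a wall differ in only one factor. Moving through walls in one factor at a time shows that the subdivision is a product of subdivisions of the $P_i$. By (P1), all such products occur. The claim is then the standard description of a product of posets with its top element removed \cite[Section 9]{Bjo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We induct on $n+\dim\Pi(P)$. Complexity is additive over components, so by Lemma \ref{lem:product} we may assume that $P$ is connected. If $n\le3$, then $P$ is a simplex, $\cx(P)=0$, and $\Bo(P)$ is empty. So let $n\ge4$. By Proposition \ref{prop:bridge}, after a rotation we have $P=Q\dn$ for a unique $Q\ne P$. In particular, $P$ is closed. There are two possibilities.

\begin{itemize}
\item \emph{Thin case:} $\dim Q=\dim P-1$. Then $Q$ is the only upper facet of $P$, and $\cx(Q)=\cx(P)$.
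\item \emph{Thick case:} $\dim Q=\dim P$. Then $\cx(Q)=\cx(P)-1$. Moreover, $P$ has at least two upper facets, since a single upper facet $F$ would satisfy $F\dn=P$, contradicting the uniqueness of $Q$.
\end{itemize}

In the thick case, every positroid subdivision of $Q$ extends to $P$ by adding the columns under the cells in the floor of $Q$. By Corollary \ref{cor:layers}, these columns form the bottom layer. Let $\Sigma_Q$ be the extension of the trivial subdivision of $Q$.

Let $t_0=\vol P$, and let $t_1>t_2>\cdots$ be the smaller values taken by $\vol I(\Sigma)$. We filter $\Bo(P)$ by the subposets
\[X_j=\{\Sigma\in\Bo(P)\mid\vol I(\Sigma)\ge t_j\}.\]

\smallskip\noindent\textbf{The first term.}
The poset $X_0$ consists of the proper subdivisions with only vertical walls. In the thin case, these are the columns under the proper subdivisions of $Q$, so $X_0\cong\Bo(Q)$. In the thick case, $\flat$ retracts $X_0$ onto a subposet with a greatest element, namely the subdivision into the columns under the upper facets of $P$. So $X_0$ is contractible.

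\smallskip\noindent\textbf{Passing from $X_{j-1}$ to $X_j$.}
Let
\[Z_j=X_{j-1}\cup\{\Sigma\in X_j\setminus X_{j-1}\mid\Sigma=\Sigma^\flat\}.\]
No element of $X_{j-1}$ refines an element of $X_j\setminus X_{j-1}$, and comparable elements of $X_j\setminus X_{j-1}$ have the same region $I$. So, by Lemma \ref{lem:flat}, applying $\flat$ outside $X_{j-1}$ retracts $X_j$ onto $Z_j$.

Fix $\Sigma\in Z_j\setminus X_{j-1}$, and put $U(\Sigma)=\{\Sigma'\in X_{j-1}\mid\Sigma'\ge\Sigma\}$. Let $\cA_0$ be the set of all next layers of $\Sigma$. For $\Sigma'\in U(\Sigma)$, let $\cA(\Sigma')$ be the nonempty set of those contained in $I(\Sigma')$.

Suppose first that $\Sigma^{\cA_0}$ is not the trivial subdivision. By Lemma \ref{lem:merge}, the map $\Sigma'\mapsto\Sigma^{\cA(\Sigma')}$ retracts $U(\Sigma)$ onto a subposet with greatest element $\Sigma^{\cA_0}$. Hence $U(\Sigma)$ is contractible.

Suppose instead that $\Sigma^{\cA_0}$ is trivial. Then $\Sigma$ consists of one cell $C\ne P$ with $C\dn=P$, together with the columns under its lower facets. By the uniqueness of $Q$, we are in the thick case and $\Sigma=\Sigma_Q$.

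By the fiber lemma, the inclusion $X_{j-1}\subseteq X_j$ is therefore a homotopy equivalence unless $\Sigma_Q\in X_j\setminus X_{j-1}$. In the thin case this gives $\Bo(P)\simeq\Bo(Q)$, and we are done by induction.

\smallskip\noindent\textbf{The exceptional step.}
In the thick case there is exactly one $j$ with $\Sigma_Q\in X_j\setminus X_{j-1}$. The argument above shows that
\[Z_j\setminus\{\Sigma_Q\}\simeq X_{j-1}\simeq X_0,\]
which is contractible. The element $\Sigma_Q$ is maximal in $Z_j$. Indeed, $U(\Sigma_Q)$ is empty by Lemma \ref{lem:merge}, and a coarsening with the same region $I$ that is fixed by $\flat$ equals $\Sigma_Q$. The elements of $Z_j$ below $\Sigma_Q$ have the same region $I$ and are fixed by $\flat$. So they are exactly the extensions of the proper subdivisions of $Q$.

Thus $Z_j$ is obtained from a contractible complex by attaching a cone over a copy of $\Bo(Q)$. It follows that $\Bo(P)\simeq Z_j$ is homotopy equivalent to the suspension of $\Bo(Q)$. Since $\cx(P)=\cx(Q)+1$, the theorem follows by induction.
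\end{proof}

\section{Flips}\label{sec:flips}

\subsection{Complexity One}

\begin{lemma}\label{lem:two}
A positroid polytope $P$ of complexity one has exactly two proper positroid subdivisions. Both are fine, and they subdivide every octahedron of $P$ in opposite ways.
\end{lemma}

\begin{proof}
By (P2), every proper subdivision is fine. So $\Bo(P)$ is an antichain, and it has two elements by Theorem \ref{thm:A}.

Let $O$ be an octahedron of $P$, with varying elements $a<b<c<d$. Consider the ratio $p_{ab}p_{cd}/(p_{ad}p_{bc})$ of the Pl\"ucker coordinates of its vertices. This ratio takes all positive values on $\Pi(O)$, which lies in the closure of $\Pi(P)$. So it takes arbitrarily large and arbitrarily small values on $\Pi(P)$. By curve selection, there are points of $\Pi(P)$ over the real Puiseux series at which its valuation is negative, and points at which it is positive. By (P4), they induce positroid subdivisions of $P$ that subdivide $O$ in opposite ways.
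\end{proof}

Call two fine subdivisions \textbf{close} if they refine a common positroid subdivision whose cells have complexity at most one.

\begin{proposition}\label{prop:close}
Close fine subdivisions are connected by flips.
\end{proposition}

\begin{proof}
Let $T,T'\le\Sigma$ be as in the definition. Group the maximal cells of $\Sigma$ of complexity one by the equivalence relation generated by sharing an octahedron. By Lemma \ref{lem:two}, on each group $T$ and $T'$ either agree on every cell or differ on every cell.

Take a group on which they differ. Keep its cells, and refine all other cells of $\Sigma$ according to $T$. A cell of the group meets a maximal cell outside the group in a face with no octahedron. By (P3) this face has complexity zero, so it is never subdivided. We therefore obtain a positroid subdivision. By Lemma \ref{lem:two}, it has exactly two proper refinements, namely $T$ and the subdivision that agrees with $T'$ on the group and with $T$ elsewhere. We treat the groups one at a time.
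\end{proof}

\begin{lemma}\label{lem:slide}
Let $T$ be a fine subdivision of a closed polytope. Then $T$ is joined to the subdivision into the columns under its cells in the roof by a sequence of fine subdivisions, each close to the next. All the subdivisions involved, including the common coarsenings, agree with $T$ on the roof.
\end{lemma}

\begin{proof}
Cells of complexity zero cannot be subdivided, so $T=T^\flat$. If the bottom layer is everything, we are done. Otherwise, choose a nonempty set $\cA$ of next layers. By Proposition \ref{prop:bridge}, the cells of $T^{\cA}$ have complexity at most one.

The new cells of $(T^{\cA})^\flat$ are columns under upper facets of cells of $T$. Taking such a column raises both $\dim$ and $\dim\Pi$ by one, so $(T^{\cA})^\flat$ is fine. It is close to $T$ and has a strictly larger bottom layer. We repeat this until the bottom layer is everything.
\end{proof}

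\subsection{Lattice Path Polytopes}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:close}, it suffices to join any two fine subdivisions by a sequence of close ones. We induct on $n$. For $n\le3$, the triangulation into alcoves is the only positroid subdivision.

Let $P$ be a lattice path polytope with $n\ge4$. We apply the previous sections with the pair $(x_1,x_2)$ in the role of $(x_n,x_1)$, so that moving up increases $x_2$ and decreases $x_1$. The image $P'$ of $P$ under
\[\pi(x)=(x_1+x_2,x_3,\dots,x_n)\]
is a lattice path polytope. A \emph{slab} is a full-dimensional piece
\[P\cap\{a\le x_1\le a+1,\ b\le x_2\le b+1\},\qquad a,b\in\ZZ.\]
Every positroid subdivision of $P$ refines the decomposition into slabs. The only inequalities of $P$ that do not factor through $\pi$ are the bounds on $x_1$ and $x_2$. Hence each slab is a translate of a closed polytope.

List the slabs as $\sigma_1,\dots,\sigma_N$ with $b-a$ weakly increasing, and put $L_j=\sigma_1\cup\dots\cup\sigma_j$. Let $R_j$ be the set of highest points of $L_j$ on vertical lines. It is a union of faces of slabs, it maps homeomorphically onto $\pi(L_j)$, and it contains the intersection of $L_j$ with the later slabs.

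A positroid subdivision $\Theta$ of $\pi(L_j)$ has a \emph{lift} to $L_j$, whose maximal cells are the full-dimensional sets $\pi^{-1}(C)\cap\sigma_i$ for $C\in\Theta$ and $i\le j$. Each of these is the column under a copy of $C$ in the roof of $\sigma_i$. By Proposition \ref{prop:bridge}, it is a positroid polytope of the same complexity as $C$. Since $x_1$ or $x_2$ is constant on every cell in $R_j$, a positroid subdivision of $R_j$ projects to one of $\pi(L_j)$. The lift of this projection induces the original subdivision on $R_j$.

Let $T$ be a fine subdivision of $P$. Let $T_j$ agree with $T$ on the slabs after $\sigma_j$, and be the lift of $\pi(T|_{R_j})$ on $L_j$. Then $T_0=T$, and $T_N$ is the lift of a fine subdivision of $P'$. We now connect $T_{j-1}$ to $T_j$.

Let $\Xi$ be a positroid subdivision of $\sigma_j$ that agrees with $T$ on the roof of $\sigma_j$. We extend it to a subdivision $\widehat\Xi$ of $P$ as follows. On the later slabs we use $T$. The set $R_{j-1}$ is covered by the floor of $\sigma_j$ and by $R_j$, so it is subdivided by $\Xi$ and $T$ together. On $L_{j-1}$ we use the lift of the projection of this subdivision.

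The map $\Xi\mapsto\widehat\Xi$ preserves refinement and does not increase the largest complexity of a cell. It sends $T|_{\sigma_j}$ to $T_{j-1}$, and it sends the subdivision of $\sigma_j$ into columns to $T_j$. So Lemma \ref{lem:slide} joins $T_{j-1}$ to $T_j$ by close subdivisions.

We have joined $T$ to the lift of a fine subdivision of $P'$. Lifts of close subdivisions are close, so any two such lifts are joined by induction.
\end{proof}

\subsection{Relation to the Snake Decompositions}

The polytope of a connected lattice path matroid is both a lattice path polytope and a positroid polytope. The dimension of its positroid cell is the number of boxes in its skew-diagram. The diagram meets $n-1$ diagonals, so the complexity is the number of its $2\times2$ squares. In particular, Bidkhori's decomposition into snakes \cite{Bid} is fine.

For a linked lattice path delta matroid $\Delta[S,T]$ on $[n]$, the feasible polytope is given by
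\[0\le x_i\le1,\qquad |S_{\ge i}|\le x_i+\dots+x_n\le|T_{\ge i}|,\]
where $S_{\ge i}=\{s\in S\mid s\ge i\}$ \cite{CSVY}. Adding a first coordinate $x_0=-(x_1+\dots+x_n)$ turns it into a lattice path polytope. The cells of its positroid subdivisions are then feasible polytopes of delta matroids. The polytopes of the linked symmetric snake paths become translates of polytopes of ordinary snakes, so the decomposition of \cite{CSVY} is also fine. Theorems \ref{thm:A} and \ref{thm:B} now give the following.

\begin{corollary}
The proper positroid subdivisions of a connected lattice path matroid polytope form a poset homotopy equivalent to $S^{m-1}$, where $m$ is the number of $2\times2$ squares in the skew-diagram. For a connected lattice path matroid or a linked lattice path delta matroid, every fine positroid subdivision, regular or not, is obtained from the snake decomposition by a sequence of flips.
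\end{corollary}

\end{document}
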